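\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ww}{\mathsf{w}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{\bf Hydrodynamic limit beyond shocks of the anharmonic chain with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the full $3\times3$ compressible Euler system, shocks included, from a chain of $N$ anharmonic oscillators with random nearest-neighbour collisions that conserve length, momentum and energy. The collisions produce a viscosity $\eps$, and we assume $N^{-1/8}\ll\eps\ll1$. For initial profiles of small total variation, the empirical profiles converge in probability to the unique entropy solution. We prove the analogous result for lattice gases with any number of species.
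\end{abstract}

\noindent{\bf Keywords}: hydrodynamic limit, anharmonic chain, conservative noise, Euler equations, shock waves, vanishing viscosity.

\section{Introduction}

We consider a ring of $N$ anharmonic oscillators,
\begin{equation}\label{chain}
\dot r_i=p_i-p_{i-1},\qquad \dot p_i=V'(r_{i+1})-V'(r_i),\qquad i\in\mathbb Z/N\mathbb Z .
\end{equation}
Here $\omega_i=(r_i,p_i)$ consists of a stretch and a momentum, and the potential satisfies
\begin{equation}\label{V}
V\in C^2(\R),\qquad V(0)=V'(0)=0,\qquad 0<\inf V''\le\sup V''<\infty .
\end{equation}
With the energy $e_i=e(\omega_i)=p_i^2/2+V(r_i)$, the chain takes the conservation form
\begin{equation}\label{cons}
\dot\zeta_i=J_{i-1}-J_i,\qquad \zeta_i=(r_i,p_i,e_i),\qquad
J_i=-\big(p_i,\;V'(r_{i+1}),\;p_iV'(r_{i+1})\big).
\end{equation}
We add random collisions. A collision of the sites $i,j$ resamples $(\omega_i,\omega_j)$ from Lebesgue measure conditioned on $\zeta_i+\zeta_j$. Let $E_{ij}$ be the corresponding averaging operator and $\mathcal A$ the Liouville operator of \eqref{chain}. On the Euler time scale the generator is
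\begin{equation}\label{gen}
\mathcal L=N\mathcal A+2\eps N^2\mathcal S,\qquad \mathcal S=\sum_i(E_{i,i+1}-1),
\end{equation}
where $\eps=\eps(N)$ tends to zero.

The macroscopic densities $u=(\rr,\pp,\ee)$ are expected to obey the compressible Euler equations in Lagrangian coordinates,
\begin{equation}\label{euler}
\partial_tu+\partial_xf(u)=0,\qquad f(u)=-\big(\pp,\;\tau(u),\;\pp\,\tau(u)\big),
\end{equation}
where $\tau(u)$ is the equilibrium tension. Solutions of \eqref{euler} in general develop shocks. The collisions spread a shock over a layer of width $\eps$, which is described by
\begin{equation}\label{visc}
\partial_tu^\eps+\partial_xf(u^\eps)=\eps\,\partial_x^2u^\eps .
\end{equation}

The Euler equations have been derived from Hamiltonian systems with noise for as long as the solution is smooth \cite{OVY,BO}. Going past the first shock is a long-standing problem. Fritz's approach is to accelerate the noise as in \eqref{gen} and to use compensated compactness \cite{FT,F,MO}. It leaves two questions open. It handles only two conservation laws, which excludes \eqref{euler}. And even for two laws, it shows that subsequential limits are weak solutions without proving that there is a unique limit.

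We answer both questions for data of small total variation, when $\eps$ decays more slowly than a fixed power of $N$. If $\eps\to0$ and $\eps^8N\to\infty$, then the empirical profiles of \eqref{gen} converge in probability to the entropy solution of \eqref{euler} constructed by Bianchini and Bressan \cite{BB} (Theorem \ref{main}). The solution may contain any number of interacting shocks, rarefactions and contact discontinuities, and genuine nonlinearity is not assumed. On a long enough ring every finite time is reached, under a smallness condition that does not depend on that time (Corollary \ref{line}).

Our starting point is the method of Ba\v nas, Yang and Zhu \cite{BYZ} for the sharp interface limit of the Cahn--Hilliard equation with singular noise, which builds on \cite{DD,ABK}. They subtract a stochastic convolution from the error and treat the rest pathwise. A stability estimate that is uniform in the width of the interface applies up to a stopping time, and the stopping time is then shown to equal the final time. We regard a shock as a sharp interface, and use the $L^1$ stability of \eqref{visc} from \cite{BB} in place of the spectral estimate of \cite{ABC}.

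Two difficulties arise. First, the theory of \cite{BB} needs small total variation, which thermal fluctuations destroy. We therefore damp the low frequencies of the stochastic convolution and pass them to the remainder as a smooth source. Second, the microscopic current must be replaced by $f$ with a polynomially small error, although the variables are unbounded and we have no spectral gap for the collisions. We do this with Stein's method and an $H^{-1}$ estimate for the energy.

The same argument applies to lattice gases with $n$ species under the condition $\eps^7N\to\infty$ (Theorem \ref{gas}). For the model of Fritz and T\'oth \cite{FT} it gives uniqueness of the limit in this regime.

Section \ref{s2} reviews earlier work, and Section \ref{s3} collects the facts we use about the chain and about \eqref{visc}. Section \ref{s4} contains the main theorem and its proof. Lattice gases are treated in Section \ref{s5}.

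\section{Overview of earlier results}\label{s2}

For smooth solutions the standard tool is Yau's relative entropy method \cite{Y}. It was applied to Hamiltonian systems with noise by Olla, Varadhan and Yau \cite{OVY}, to the anharmonic chain by Braxmeier-Even and Olla \cite{BO}, and to lattice gases with several conservation laws by T\'oth and Valk\'o \cite{TV}. Its Gronwall constant involves the Lipschitz norm of the solution. Applied to \eqref{visc} after a shock has formed, it loses a factor $e^{CT/\eps}$, and so cannot go below viscosities of order $1/\log N$.

For one conservation law, Rezakhanlou \cite{R} proved convergence of attractive particle systems to the entropy solution for all times. For two conservation laws, Fritz and T\'oth \cite{FT} considered a three-state lattice gas with viscosity $N^{-1/2}\ll\eps\ll1$. They showed that its limit distributions are concentrated on entropy solutions of the Leroux system
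\begin{equation}\label{leroux}
\partial_t\rho+\partial_x(\rho v)=0,\qquad \partial_tv+\partial_x(\rho+v^2)=0 .
\end{equation}
Fritz \cite{F} and Marchesani and Olla \cite{MO} treated the chain \eqref{chain} with a strong noise that fixes the temperature and does not conserve energy. They obtained weak solutions of the $2\times2$ system of isothermal elasticity along subsequences. These results allow larger data and smaller viscosities than ours. To our knowledge, convergence past shocks with polynomially small viscosity has not been proved for \eqref{euler}, nor has the limit been identified uniquely in the models just mentioned.

On the deterministic side, Bianchini and Bressan \cite{BB} proved that solutions of \eqref{visc} with small total variation converge, for every strictly hyperbolic system, to the trajectories of a Lipschitz semigroup. Bressan and De Lellis \cite{BD} showed that every Liu-admissible weak solution with values in the domain of this semigroup is one of its trajectories.

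Several of our tools come from elsewhere. The collisions are of the type introduced in \cite{KMP}, and the vector field \eqref{X} below generates the noise in \cite{OX}. Local equilibrium is deduced from entropy production as in \cite{GPV,KL}. To quantify it we use Stein's equation \cite{S}, in a way reminiscent of the entropy dissipation estimate for the Landau equation in \cite{DV}. Our auxiliary equation \eqref{Y} has the form of the nudging scheme of \cite{AOT}. The telescoping argument in Proposition \ref{stab} is the usual error estimate for Lipschitz semigroups \cite{B}.

\section{Notation and preliminaries}\label{s3}

Fix $T>0$, and let $\T=\R/\mathbb Z$ and $Q_t=(0,t)\times\T$. Functions on $\T$ are identified with periodic functions on $\R$. We write $\TV$ for the total variation and set $\|a\|_{BV}=\|a\|_{L^\infty}+\TV(a)$, always taking right-continuous representatives. The constants in $\lesssim$ and $\simeq$ may depend on $V$, $T$ and the reference state $u_*$ fixed below. They never depend on $N$ or $\eps$.

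Put $w_i=1+e_i$ and $\ww=N^{-1}\sum_iw_i$. The quantity $\ww$ is conserved. By \eqref{V},
\[
e(\omega)\simeq|\omega|^2,\qquad |\zeta_i|\lesssim w_i,\qquad |J_i|\lesssim w_i+w_{i+1}.
\]
For $i\ne j$ define the vector field
\begin{equation}\label{X}
X_{ij}=(p_i-p_j)(\partial_{r_i}-\partial_{r_j})-\big(V'(r_i)-V'(r_j)\big)(\partial_{p_i}-\partial_{p_j}).
\end{equation}

\begin{lemma}\label{coll}
There is $c>0$ such that, for $i\ne j$ and every $C^1$ function $\Phi$,
\[
E_{ij}\zeta_i=\tfrac12(\zeta_i+\zeta_j),\qquad E_{ij}X_{ij}\Phi=0,\qquad E_{ij}(e_ie_j)\ge c\,(e_i+e_j)^2 .
\]
\end{lemma}

\begin{proof}
Write $\omega_i=\omega_c+\xi$ and $\omega_j=\omega_c-\xi$. A collision preserves $\omega_c$ and
\[
H(\xi)=e(\omega_c+\xi)+e(\omega_c-\xi).
\]
The function $H$ is even, and its Hessian lies between two fixed positive multiples of the identity. If $\xi=0$, nothing moves and the claims are clear. Otherwise $\xi$ is resampled on a closed level curve of $H$, with law proportional to $ds/|\nabla H|$.

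This law is symmetric under $\xi\mapsto-\xi$, which gives the first claim. It is also the time average along the periodic orbit of the Hamiltonian vector field of $H$. That field is $X_{ij}$, which gives the second claim.

The polar angle of $\xi$ has density proportional to $|\xi|^2/(\xi\cdot\nabla H)\simeq1$. Hence $|\omega_c\cdot\xi|\le\frac12|\omega_c||\xi|$ with probability bounded below. On this event $|\omega_c\pm\xi|^2\ge\frac12(|\omega_c|^2+|\xi|^2)$, so $e_ie_j\gtrsim(e_i+e_j)^2$.
\end{proof}

The single-site Gibbs measures have densities proportional to
\[
\exp\Big(-\frac1\vartheta\Big[\frac{(p-\pp)^2}{2}+V(r)-\tau r\Big]\Big),\qquad \tau,\pp\in\R,\quad\vartheta>0 .
\]
They form a regular exponential family with statistic $\zeta$. The mean of $\zeta$ is therefore a smooth diffeomorphism from the parameter set onto the open convex set
\[
\mathcal U=\{(\rr,\pp,\ee):\ \ee>\pp^2/2+V(\rr)\}.
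\]
We denote by $\pi_u$ the Gibbs measure with mean $u$, and by $\tau(u)$ its tension parameter. This defines $f$ on $\mathcal U$.

The system \eqref{euler} is strictly hyperbolic. Indeed, the tension and the thermodynamic entropy $S$ are functions of $\rr$ and $\mathsf h=\ee-\pp^2/2$. The Hessian of $S$ is negative definite and $\nabla S=(-\tau,1)/\vartheta$. The eigenvalues of $Df$ are $0$ and $\pm\mathsf c$, where
\[
\mathsf c^2=\partial_{\rr}\tau+\tau\,\partial_{\mathsf h}\tau=-\vartheta\,D^2S\big[(1,\tau),(1,\tau)\big]>0 .
\]

The rest of this section applies to any smooth flux $f$ that is strictly hyperbolic near a state $u_*\in\R^n$. Let $B_a$ be the closed ball of radius $a$ about $u_*$. Fix $\varrho>0$ such that $f$ is smooth and strictly hyperbolic near $B_{3\varrho}$, and fix $\tilde f\in C_c^\infty(\R^n;\R^n)$ equal to $f$ on $B_{3\varrho}$. For bounded data and $F\in L^1_tL^\infty_x$, the equation
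\begin{equation}\label{forced}
\partial_tY+\partial_x\tilde f(Y)=\eps\,\partial_x^2Y+F
\end{equation}
has a unique bounded mild solution on $\R$ on each finite time interval. We write $S^\eps_t$ for the solution operator when $F=0$.

\begin{theorem}[{\cite[Theorem 1]{BB}}]\label{BB}
There are $\delta_0>0$ and $L\ge1$ with the following property. Suppose that $a:\R\to\R^n$ satisfies $a(-\infty)\in B_{\delta_0}$ and $\TV(a)\le\delta_0$, and that $b$ satisfies the same conditions. Then for all $\eps>0$ and $t\ge0$,
\[
\TV(S^\eps_ta)\le L\,\TV(a),\qquad \|S^\eps_ta-S^\eps_tb\|_{L^1(\R)}\le L\|a-b\|_{L^1(\R)} .
\]
As $\eps\to0$, $S^\eps_ta$ converges in $L^1_{\rm loc}$ to $S_ta$, where $t\mapsto S_ta$ is a Liu-admissible weak solution of $\partial_tu+\partial_xf(u)=0$.
\end{theorem}

We decrease $\delta_0$ so that $(1+L)\delta_0\le\varrho$. All these solutions then take values in $B_\varrho$. To pass from the line to the circle we use the following lemma.

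\begin{lemma}\label{speed}
Let $Y,Y'$ solve \eqref{forced} with sources $F,F'$, and let $y=Y-Y'$.
\begin{enumerate}
\item[(i)] For $0\le t\le\eps$,
$\ \|y(t)\|_{L^1(\R)}\lesssim\|y(0)\|_{L^1(\R)}+\int_0^t\|F-F'\|_{L^1(\R)}ds$.
\item[(ii)] There is $c_*>0$, depending only on $\tilde f$, with the following property. If the data and the sources agree on $|x-x_0|<a$, then for all $t\ge0$,
\[
|y(t,x_0)|\lesssim e^{(c_*t-a)/\eps}\Big(\|y(0)\|_{L^\infty}+\int_0^t\|F-F'\|_{L^\infty}ds\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale space and time so that $\eps=1$. Consider either the $L^1$ norm or the norm $\sup_xe^{-|x-x_0|}|y(x)|$. For $t\le1$ the operators $e^{t\partial_x^2}$ and $t^{1/2}\partial_xe^{t\partial_x^2}$ are uniformly bounded in both norms. Since $\tilde f$ is Lipschitz, Duhamel's formula and the singular Gronwall lemma give (i), and the same bound in the weighted norm. Iterating the latter over unit time steps gives (ii).
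\end{proof}

Put $K=\lceil c_*T\rceil+2$ and $\delta(T)=\delta_0/(4L^2(K+1))$. From now on $u_0:\T\to\R^n$ satisfies
\begin{equation}\label{small}
\|u_0-u_*\|_{BV(\T)}\le\delta(T).
\end{equation}
Let $u_0^K$ equal $u_0$ on $[-K,K)$ and $u_*$ elsewhere. Then $\TV(u_0^K)\le\delta_0/(2L^2)$. By Lemma \ref{speed}(ii), the periodic solution $u^\eps(t)=S^\eps_tu_0$ differs from $S^\eps_tu_0^K$ by $O(e^{-1/\eps})$ on $[0,T]\times[0,1]$. Hence, for each $t\le T$, $u^\eps(t)$ converges boundedly and in $L^1(\T)$ to a limit $u(t)$ with values in $B_\varrho$. We call $u$ \emph{the entropy solution} with datum $u_0$. For $\varphi\in C^\infty(\T)$ and $t\le T$ it satisfies
\begin{equation}\label{weak}
\int_\T\varphi\,u(t)=\int_\T\varphi\,u_0+\int_{Q_t}\varphi'f(u).
\end{equation}

\section{The hydrodynamic limit for the anharmonic chain}\label{s4}

We first extend Theorem \ref{BB} to equations with a small source. The statement holds for every flux considered in Section \ref{s3}.

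\begin{proposition}\label{stab}
There are $c_1,\eps_0\in(0,1)$ such that the following holds for $\eps\le\eps_0$ and $t_*\le T$. Let $Y$ solve \eqref{forced} on $Q_{t_*}$ with $Y(0)=u_0$, and assume
\[
[F]:=\|F\|_{L^1(Q_{t_*})}+\eps\|\partial_xF\|_{L^1(Q_{t_*})}\le c_1\eps .
\]
Then $Y$ takes values in $B_{2\varrho}$, and
\[
\sup_{t\le t_*}\|Y(t)-u^\eps(t)\|_{L^1(\T)}\lesssim[F]+e^{-1/\eps}.
\]
\end{proposition}

\begin{proof}
We begin with the problem on the line, with datum $u_0^K$ and with the norms in $[F]$ taken over $(0,t_*)\times\R$. Rescaling to $\eps=1$ divides both $[F]$ and $L^1$ distances by $\eps$. So we may assume $\eps=1$, provided our constants do not depend on $t_*$.

Let $U(t)=S^1_tu_0^K$, so that $\TV(U(t))\le\delta_0/(2L)$, and let $y=Y-U$. For $y\in W^{1,1}(\R)$,
\[
\big\|\partial_x\big(\tilde f(U+y)-\tilde f(U)\big)\big\|_{L^1}\lesssim\|\partial_xy\|_{L^1}+\|y\|_{L^\infty}\TV(U)\lesssim\|\partial_xy\|_{L^1}.
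\]
Picard iteration therefore shows that $y$ is locally bounded in time with values in $W^{1,1}$. For $s<t$, Duhamel's formula gives
\[
\|\partial_xy(t)\|_{L^1}\lesssim\frac{\|y(s)\|_{L^1}}{\sqrt{t-s}}+[F]+\int_s^t\frac{\|\partial_xy(t')\|_{L^1}}{\sqrt{t-t'}}\,dt'.
\]
Since $y(0)=0$, the singular Gronwall lemma yields
\begin{equation}\label{smoothing}
\|\partial_xy(t)\|_{L^1}\lesssim\|y((t-1)_+)\|_{L^1}+[F].
\end{equation}

Suppose that $\TV(Y(t))\le\delta_0/L$ for all $t\le\bar t$, as is the case for $\bar t=0$. For $t\le\bar t$, choose $0=t_0<\dots<t_k=t$ with steps at most $1$. Then
\[
y(t)=\sum_{l=0}^{k-1}\Big(S^1_{t-t_{l+1}}Y(t_{l+1})-S^1_{t-t_{l+1}}S^1_{t_{l+1}-t_l}Y(t_l)\Big).
\]
Both $Y(t_{l+1})$ and $S^1_{t_{l+1}-t_l}Y(t_l)$ tend to $u_*$ at $-\infty$ and have variation at most $\delta_0$. Theorem \ref{BB} and Lemma \ref{speed}(i) give $\|y(t)\|_{L^1}\lesssim[F]$. If $c_1$ is small, \eqref{smoothing} now implies
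\[
\TV(Y(t))\le\frac{\delta_0}{2L}+C[F]\le\frac{\delta_0}{L}\qquad\text{for }t\le(\bar t+1)\wedge t_* .
\]
By induction, $Y$ takes values in $B_\varrho$ and $\|y(t)\|_{L^1}\lesssim[F]$ on all of $[0,t_*]$.

We return to the periodic problem and the original variables. Replace $u_0$ by $u_0^K$, and multiply $F$ by a fixed smooth cutoff that equals $1$ on $[-K,K]$. The new source has norm at most $C[F]$ on the line, so the above applies after decreasing $c_1$. Since $\int_0^{t_*}\|F\|_{L^\infty}dt\le c_1$, Lemma \ref{speed}(ii) shows that the truncation changes $Y$ and $u^\eps$ on $[0,1]$ by $O(e^{-1/\eps})$. Both assertions follow.
\end{proof}

Now let $u_*\in\mathcal U$, and start the process \eqref{gen} from the local Gibbs measure
\[
\mu_0=\bigotimes_i\pi_{u_0(i/N)} .
\]
Fix $\kappa\in C_c^\infty(-1,1)$ with $\kappa\ge0$ and $\sum_{k\in\mathbb Z}\kappa(\cdot+k)=1$. Set
\[
\ell=\lceil(\eps N^2)^{1/3}\rceil,\qquad \kappa_i(x)=\frac1\ell\,\kappa\Big(\frac{Nx-i}{\ell}\Big),\quad x\in\T,
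\]
where $Nx-i$ is taken modulo $N$. Since $\ell$ is an integer, $\sum_i\kappa_i=1$. Moreover,
\begin{equation}\label{weights}
\int_\T\kappa_i=\frac1N,\qquad \kappa_i\lesssim\frac1\ell,\qquad
\|\partial_x^k\kappa_i\|_{L^1}\lesssim\frac1N\Big(\frac N\ell\Big)^k\quad(k\le3).
\end{equation}
For a sequence $(a_i)$ we write $\bar a(x)=\sum_i\kappa_i(x)a_i$. The empirical profile is $u^N=\bar\zeta$.

\begin{theorem}[\bf Main Theorem]\label{main}
Assume \eqref{V} and \eqref{small}. There are $C,\eps_0>0$ such that, for $N^{-1/8}\le\eps\le\eps_0$ and $\eps\le\lambda\le1$,
\begin{equation}\label{rate}
\PP\Big[\|u^N-u^\eps\|_{L^1(Q_T)}\le C\lambda\eps\Big]\ge1-\frac{C}{\lambda\,(\eps^8N)^{1/3}} .
\end{equation}
If $\eps\to0$ and $\eps^8N\to\infty$, then $u^N$ converges in $L^1(Q_T)$, in probability, to the entropy solution $u$ of \eqref{euler}. In addition, for every $\varphi\in C^\infty(\T)$,
\begin{equation}\label{hydro}
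\sup_{t\le T}\Big|\frac1N\sum_i\varphi\Big(\frac iN\Big)\zeta_i(t)-\int\varphi(x)\,u(t,x)\,dx\Big|\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{rate}, the distance to $u^\eps$ is $o(\eps)$, which is smaller than the width of a shock layer. We do not expect the exponent $1/8$ to be optimal. The proof does not cover large data, the whole range $\eps\gg N^{-1/2}$ of \cite{FT,F,MO}, or collisions at a bounded microscopic rate, which correspond to $\eps\simeq1/N$.
\end{remark}

The smallness condition \eqref{small} depends on $T$ only because waves travel around the ring.

\begin{corollary}\label{line}
Let $a:\R\to\mathcal U$ satisfy $\|a-u_*\|_{BV(\R)}\le\delta(1)/2$. Let $T>0$ and $\varphi\in C_c^\infty(-b,b)$ be arbitrary, and fix an integer $\Lambda>\max\{T,2b+2c_*T\}$. Run \eqref{gen} on the ring with sites $-\Lambda N/2\le i<\Lambda N/2$, starting from $\bigotimes_i\pi_{a(i/N)}$. If $\eps\to0$ and $\eps^8N\to\infty$, then \eqref{hydro} holds with $u(t)=S_ta$.
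\end{corollary}

\begin{proof}
Speeding up time by the factor $\Lambda$ gives the process \eqref{gen} with parameters $\Lambda N$ and $\eps/\Lambda$. Its initial profile is the periodic extension of $a(\Lambda\,\cdot)|_{[-1/2,1/2)}$, which satisfies \eqref{small} with final time $1$. So Theorem \ref{main} applies. Letting the viscosity vanish in Lemma \ref{speed}(ii), we see that the periodic entropy solution equals $(S_{\Lambda t}a)(\Lambda x)$ for $|x|<\frac12-c_*t$. This region contains $\{t\le T/\Lambda,\ |x|\le b/\Lambda\}$.
\end{proof}

\subsection{Proof of the Main Theorem}

Throughout the proof $N^{-1/8}\le\eps\le\eps_0$, and we put $m=1/\eps$. For small $\eps_0$,
\begin{equation}\label{scales}
1\le m\le\ell\le N/10,\qquad \eps N\le\ell^2,\qquad \ell^3\lesssim N^2 .
\end{equation}
All the random errors will be of order at most
\begin{equation}\label{size}
(m/\ell)^{1/2}\simeq\eps^2(\eps^8N)^{-1/3}.
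\end{equation}

\subsubsection{The decomposition of the empirical profile}

By \eqref{cons}, Lemma \ref{coll} and the identity $\kappa_{i+1}(x)=\kappa_i(x-1/N)$,
\[
N\mathcal Au^N=-\partial_x\int_0^1\bar J\Big(x-\frac sN\Big)ds,\qquad
2N^2\mathcal Su^N=\partial_x^2\int_{-1}^1(1-|s|)\,u^N\Big(x+\frac sN\Big)ds .
\]
Consequently
\begin{equation}\label{uN}
du^N=\big(\eps\,\partial_x^2u^N-\partial_x\mathcal J\big)dt+dM,\qquad \mathcal J=\bar J+\mathcal E .
\end{equation}
By Taylor's formula, \eqref{weights} and \eqref{scales}, the discretization error $\mathcal E$ satisfies
\begin{equation}\label{disc}
\|\mathcal E\|_{L^1(\T)}\lesssim\frac1N\|\partial_x\bar J\|_{L^1}+\frac{\eps}{N^2}\|\partial_x^3u^N\|_{L^1}
\lesssim\Big(\frac1\ell+\frac{\eps N}{\ell^3}\Big)\ww\lesssim\frac{\ww}{\ell}.
\end{equation}
The martingale is $M=\sum_i(\kappa_i-\kappa_{i+1})M^i$, where $M^i$ is the compensated sum of the jumps of $\zeta_i$ caused by the bond $(i,i+1)$. The $M^i$ are orthogonal, have paths of finite variation, and satisfy
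\begin{equation}\label{bracket}
d\langle M^i\rangle\lesssim\eps N^2(w_i+w_{i+1})^2\,dt .
\end{equation}

Let $\alpha=\eta\eps$, where the constant $\eta\in(0,1]$ will be fixed in Section \ref{local}. Define
\[
\Pi=(1-\alpha^2\partial_x^2)^{-1},\qquad P_t=\exp\big(t\eps(\partial_x^2-\alpha^{-2}\Pi)\big).
\]
On $L^1(\T)$ we have $\|\Pi\|\le1$ and $\|\partial_x\Pi\|\le1/\alpha$. We also have, with an absolute constant $C_0\ge1$,
\begin{equation}\label{P}
\int_0^\infty\|P_t\|_{L^1\to L^1}dt\le C_0\eta^2\eps,\qquad
\int_0^\infty\|\partial_xP_t\|_{L^1\to L^1}dt\le C_0\eta .
\end{equation}
To see this, note that $P_t$ is convolution on $\R$ with $\alpha^{-1}k_s(\cdot/\alpha)$, where $s=\eps t/\alpha^2$ and
\[
\hat k_s(\xi)=\exp\big(-s[\xi^2+(1+\xi^2)^{-1}]\big).
\]
It is enough to show $\|k_s\|_{L^1}+s^{1/2}\|k_s'\|_{L^1}\lesssim e^{-s/2}$. For $s\le1$ this follows from the heat kernel bounds, because $(1-\partial_x^2)^{-1}$ is bounded on $L^1$. For $s\ge1$ it follows from $\|k\|_{L^1}\lesssim\|\hat k\|_{H^1}$ and $\xi^2+(1+\xi^2)^{-1}\ge\frac34+\frac14\xi^2$.

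We introduce the stochastic convolution
\begin{equation}\label{Z}
Z(t)=P_t\big(u^N(0)-u_0\big)+\int_0^tP_{t-s}\,dM(s).
\end{equation}
For each realization of the process, let $Y$ be the bounded mild solution of
\begin{equation}\label{Y}
\partial_tY+\partial_x\tilde f(Y)=\eps\,\partial_x^2Y+\eps\alpha^{-2}\,\Pi(u^N-Y),\qquad Y(0)=u_0 .
\end{equation}
It exists on $[0,T]$, because $\tilde f$ is Lipschitz and $u^N$ is bounded along each path. Subtracting \eqref{Y} from \eqref{uN}, we find that $R=u^N-Y$ satisfies
\begin{equation}\label{R}
R(t)=Z(t)-\int_0^t\partial_xP_{t-s}\big(\mathcal J-\tilde f(Y)\big)(s)\,ds .
\end{equation}

\subsubsection{Estimates for the energy and the entropy production}

The choice of $\mu_0$ gives $\E\,\ww^2\lesssim1$. We also need second moments of the individual energies.

\begin{lemma}\label{energy}
$\displaystyle\int_0^T\frac1N\sum_i\E\,w_i(t)^2\,dt\lesssim m$.
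\end{lemma}

\begin{proof}
Let $e_{\rm av}=\ww-1$ be the mean energy. Define $h_i$ by $h_i-h_{i-1}=e_i-e_{\rm av}$ and $\sum_ih_i=0$, and let $\Xi=\sum_ih_i^2$. Then $|h_i|\le N\ww$, so $\Xi\le N^3\ww^2$. By \eqref{cons},
\[
\mathcal A\,\Xi=2\sum_ih_i\,p_iV'(r_{i+1})\lesssim N^2\ww^2 .
\]

Suppose that a collision on $(i,i+1)$ changes $e_i$ by $\Delta$. It adds $\Delta$ to $h_i$ and then recentres $h$, so it increases $\Xi$ by at most $2h_i\Delta+\Delta^2$. By Lemma \ref{coll}, $\Delta$ has mean $\frac12(e_{i+1}-e_i)$. Since $e_i+e_{i+1}$ is conserved, the second moment of $\Delta$ is
\[
\tfrac12(e_i^2+e_{i+1}^2)-E_{i,i+1}(e_ie_{i+1})\le\tfrac12(e_i^2+e_{i+1}^2)-c\,e_i^2 .
\]
Summation by parts gives $\sum_ih_i(e_{i+1}-e_i)=Ne_{\rm av}^2-\sum_ie_i^2$. Therefore $\mathcal S\,\Xi\le N\ww^2-c\sum_ie_i^2$, and
\[
\mathcal L\,\Xi\le CN^3\ww^2-2c\,\eps N^2\sum_ie_i^2 .
\]
Given its initial state, the process stays in a compact set, so Dynkin's formula applies. As $\Xi\ge0$, we obtain $\eps N^2\int_0^T\sum_i\E\,e_i^2\,dt\lesssim N^3\,\E\,\ww^2$.
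\end{proof}

Let $\pi=\pi_{u_*}^{\otimes N}$. The Hamiltonian flow preserves $\pi$, and each $E_{ij}$ is a conditional expectation with respect to $\pi$. Let $\mu_t$ be the law of the process, and put
\[
\psi_t=(d\mu_t/d\pi)^{1/2},\qquad D_{ij}(t)=\|\psi_t-E_{ij}\psi_t\|^2_{L^2(\pi)} .
\]

\begin{lemma}\label{entropy}
We have
\begin{equation}\label{D}
\int_0^T\frac1N\sum_iD_{i,i+1}\,dt\lesssim\ell^{-3}.
\end{equation}
Moreover, $D_{ij}\le4(j-i)\sum_{k=i}^{j-1}D_{k,k+1}$ for $i<j<i+N$.
\end{lemma}

\begin{proof}
The relative entropy $\mathcal H(t)=\int\psi_t^2\log\psi_t^2\,d\pi$ is nonnegative, and $\mathcal H(0)\lesssim N$. The Hamiltonian flow does not change it. From $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$ we get
\[
\mathcal H(T)+8\eps N^2\int_0^T\sum_iD_{i,i+1}\,dt\le\mathcal H(0).
\]
For initial densities bounded above and below, the differentiation is justified by composing with the Hamiltonian flow. This turns the forward equation into a linear differential equation in $L^1(\pi)$ with bounded coefficients. The general case follows by truncation, since $D_{ij}$ depends continuously on the density in $L^1(\pi)$. As $\eps N^2\simeq\ell^3$, this proves \eqref{D}.

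Let $\sigma_k$ be the unitary operator that exchanges the sites $k$ and $k+1$. It fixes the range of $E_{k,k+1}$, so $\|\psi_t-\sigma_k\psi_t\|\le2D_{k,k+1}^{1/2}$. We can write $E_{ij}=\Sigma^{-1}E_{i,i+1}\Sigma$, where $\Sigma$ is a product of $\sigma_{i+1},\dots,\sigma_{j-1}$, each used once. Hence
\[
D_{ij}^{1/2}=\|(1-E_{i,i+1})\Sigma\psi_t\|\le D_{i,i+1}^{1/2}+\|\Sigma\psi_t-\psi_t\|\le2\sum_{k=i}^{j-1}D_{k,k+1}^{1/2}.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsubsection{Estimate for $Z$}

\begin{lemma}\label{Zest}
$\E\|Z\|_{L^1(Q_T)}\lesssim(m/\ell)^{1/2}$.
\end{lemma}

\begin{proof}
The sites are initially independent and $u_0$ has bounded variation. Together with \eqref{scales}, this gives
\begin{equation}\label{init}
\E\|u^N(0)-u_0\|_{L^1(\T)}\lesssim\ell^{-1/2}+\ell/N\lesssim\ell^{-1/2}.
\end{equation}
In view of \eqref{P}, this bounds the first term in \eqref{Z}.

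The symbol of $P_t$ is at most $e^{-\eps t\xi^2}$. By Plancherel's identity and \eqref{weights},
\[
\int_0^\infty\|P_t(\kappa_i-\kappa_{i+1})\|_{L^2}^2\,dt\le\frac{\|\kappa_i\|_{L^2}^2}{2\eps N^2}\lesssim\frac{1}{\eps N^3\ell}.
\]
The It\^o isometry, \eqref{bracket} and Lemma \ref{energy} now give
\[
\E\Big\|\int_0^\cdot P_{\cdot-s}\,dM(s)\Big\|^2_{L^2(Q_T)}\lesssim\frac1\ell\int_0^T\frac1N\sum_i\E\,w_i^2\,dt\lesssim\frac m\ell .\qedhere
\]
\end{proof}

\subsubsection{Estimate for the current}

We begin with a general averaging lemma. Let $W_{ij}$ be the sum of $w_k$ over the set of sites $k$ at distance at most $1$ from $\{i,j\}$. A collision of $i$ and $j$ does not change $W_{ij}$. Let $\theta_i=\theta(\omega_i,\omega_{i+1})$ be a vector-valued observable with $|\theta_i|\lesssim w_i+w_{i+1}$, and put $\Theta=\bar\theta$.

\begin{lemma}\label{avg}
Let $b$ be a fixed Lipschitz function, and suppose that
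\[
b(\Theta)=\sum_{i,j}\kappa_i\kappa_j\,\Psi_{ij}(\omega;\Theta),
\]
where
\[
|\Psi_{ij}(\omega;z)|+|\nabla_z\Psi_{ij}(\omega;z)|\lesssim W_{ij}.
\]
Suppose also that $E_{ij}\Psi_{ij}(\cdot\,;z)=0$ for every fixed $z$ whenever $|i-j|\ge2$. Then
\[
\E\|b(\Theta)\|_{L^1(Q_T)}\lesssim(m/\ell)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\gamma=(m/\ell)^{1/2}\le1$ and $\Gamma=b/\sqrt{b^2+\gamma^2}$. Then $|\Gamma|\le1$, the Lipschitz constant of $\Gamma$ is $O(1/\gamma)$, and
\[
|b(\Theta)|\le\gamma+\sum_{i,j}\kappa_i\kappa_jH_{ij},\qquad H_{ij}=\Gamma(\Theta)\Psi_{ij}(\omega;\Theta),\qquad |H_{ij}|\lesssim W_{ij}.
\]
After taking expectations and integrating over $Q_T$, the terms with $|i-j|\le1$ contribute $O(1/\ell)$.

Let $|i-j|\ge2$. A collision of $i$ and $j$ changes at most four of the $\theta_k$, so it changes $\Theta$ by $O(W_{ij}/\ell)$. The map $z\mapsto\Gamma(z)\Psi_{ij}(\omega;z)$ has Lipschitz constant $O(W_{ij}/\gamma)$, and its $E_{ij}$-average vanishes for fixed $z$. Freezing $z$ at the value of $\Theta$ before the collision gives
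\[
|E_{ij}H_{ij}|\lesssim\frac{W_{ij}^2}{\gamma\ell}.
\]
Next, $H_{ij}-E_{ij}H_{ij}$ integrates to zero against $(E_{ij}\psi_t)^2\,d\pi$. Therefore
\begin{align*}
\Big|\int(H_{ij}-E_{ij}H_{ij})\,d\mu_t\Big|
&\lesssim\int W_{ij}\,(\psi_t+E_{ij}\psi_t)\,|\psi_t-E_{ij}\psi_t|\,d\pi\\
&\le2\,\big(\E\,W_{ij}(t)^2\big)^{1/2}D_{ij}(t)^{1/2}.
\end{align*}
In the last step we used that multiplication by $W_{ij}$ commutes with $E_{ij}$.

Only sites within distance $\ell$ of $Nx$ carry weight at $x$. So Lemmas \ref{energy} and \ref{entropy} give
\[
\int_{Q_T}\sum_{i,j}\kappa_i\kappa_j\,\E\,W_{ij}^2\lesssim m,\qquad
\int_{Q_T}\sum_{i\ne j}\kappa_i\kappa_jD_{ij}\lesssim\frac{\ell^2}{N}\int_0^T\sum_kD_{k,k+1}\,dt\lesssim\frac1\ell .
\]
By the Cauchy--Schwarz inequality,
\[
\E\|b(\Theta)\|_{L^1(Q_T)}\lesssim\gamma+\frac1\ell+\frac{m}{\gamma\ell}+\Big(\frac m\ell\Big)^{1/2}\lesssim\gamma .\qedhere
\]
\end{proof}

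The functions $\Psi_{ij}$ will be built from solutions of Stein's equation. Let $\rho$ be the probability density proportional to $e^{-(V(r)-\tau r)/\vartheta}$, let $\langle\cdot\rangle_{\tau,\vartheta}$ denote its mean, and set
\[
\mathcal T_{\tau,\vartheta}\phi=(V'-\tau)\phi-\vartheta\phi'.
\]

\begin{lemma}\label{stein}
Let $G(r)=r$ or $G(r)=V(r)$. The equation $\mathcal T_{\tau,\vartheta}\phi=G-\langle G\rangle_{\tau,\vartheta}$ has a solution $\phi=\phi_G(r;\tau,\vartheta)$ such that
\[
|\phi|\lesssim1+|r|,\qquad |\phi'|+|\nabla_{\tau,\vartheta}\phi|+|\nabla_{\tau,\vartheta}\phi'|\lesssim1,
\]
uniformly for $(\tau,\vartheta)$ in compact subsets of $\R\times(0,\infty)$.
\end{lemma}

\begin{proof}
Since $(\vartheta\rho\phi)'=-\rho\,\mathcal T\phi$, we have
\begin{equation}\label{steinf}
\vartheta\rho(r)\phi(r)=\int_r^\infty\rho\,\mathcal T\phi=-\int_{-\infty}^r\rho\,\mathcal T\phi
\end{equation}
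whenever $\phi$ and $\mathcal T\phi$ grow at most polynomially. By \eqref{V}, $\rho(r+y)\le e^{-c|r||y|}\rho(r)$ when $|r|$ is large and $ry>0$. For such $\phi$ and $k=1,2$, it follows that
\begin{equation}\label{gain}
|\mathcal T\phi|\lesssim(1+|r|)^k\quad\Longrightarrow\quad|\phi|\lesssim(1+|r|)^{k-1}.
\end{equation}

Define $\phi$ by \eqref{steinf}, with $G-\langle G\rangle$ in place of $\mathcal T\phi$. Then $\phi$ solves the equation and $|\phi|\lesssim1+|r|$. The formula and the equation show that the derivatives in the statement grow at most polynomially. Differentiating the equation gives
\begin{gather*}
\mathcal T\phi'=G'-V''\phi,\qquad
\mathcal T\partial_\tau\phi=\phi-\partial_\tau\langle G\rangle,\qquad
\mathcal T\partial_\vartheta\phi=\phi'-\partial_\vartheta\langle G\rangle,\\
\mathcal T\partial_\tau\phi'=\phi'-V''\partial_\tau\phi,\qquad
\mathcal T\partial_\vartheta\phi'=\phi''-V''\partial_\vartheta\phi .
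\end{gather*}
Apply \eqref{gain} with $k=1$ to these five equations in turn. For the last one, note that the first equation and $|\phi'|\lesssim1$ imply $|\phi''|\lesssim1+|r|$.
\end{proof}

\begin{proposition}\label{current}
There are a constant $A\ge1$ and a random function $g\ge0$ such that, everywhere in $Q_T$,
\begin{equation}\label{lip}
|\mathcal J-f(v)|\le A|u^N-v|+g\qquad\text{for all }v\in B_{2\varrho},
\end{equation}
and $\E\|g\|_{L^1(Q_T)}\lesssim(m/\ell)^{1/2}$.
\end{proposition}

\begin{proof}
Take
\[
\theta_i=\big(r_i,\ p_i,\ e_i,\ p_i^2,\ V'(r_i),\ r_iV'(r_i),\ V'(r_{i+1}),\ p_iV'(r_{i+1})\big).
\]
Denote the last two components of $\Theta$ by $\tau_+$ and $q$, so that $\bar J=-(\bar p,\tau_+,q)$. The empirical tension and temperature,
\[
\hat\tau=\overline{V'(r)},\qquad \hat\vartheta=\overline{p^2}-\bar p^{\,2},
\]
are functions of $\Theta$, and so is $\bar V=\bar e-\overline{p^2}/2$. Let $d=\sum_i|\kappa_{i-1}-\kappa_i|\,w_i$. Then
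\begin{equation}\label{d}
\|d\|_{L^1(\T)}\lesssim\ww/\ell,\qquad |\tau_+-\hat\tau|\lesssim d,\qquad |\Theta|\lesssim1+|u^N|+d .
\end{equation}

Choose $\vartheta_0>0$ such that $\ee-\pp^2/2-V(\rr)\ge3\vartheta_0$ on $B_{3\varrho}$. By \eqref{d}, there is $\chi\in C_c^\infty(\R^8)$ with $\chi(\Theta)=1$ whenever $u^N\in B_{3\varrho}$ and $d\le1$. Let $\chi_1$ be the product of $\chi$ with a smooth function of $\hat\vartheta$ that equals $1$ on $[\vartheta_0,\infty)$ and vanishes on $(-\infty,\vartheta_0/2]$. Define four smooth, compactly supported functions of $\Theta$:
\begin{align*}
b_1&=\chi\,(q-\bar p\,\tau_+),&
b_2&=\chi\,\big(\overline{rV'(r)}-\hat\tau\bar r-\hat\vartheta\big),\\
b_3&=\chi_1\big(\bar r-\langle r\rangle_{\hat\tau,\hat\vartheta}\big),&
b_4&=\chi_1\big(\bar V-\langle V\rangle_{\hat\tau,\hat\vartheta}\big).
\end{align*}

\emph{Step 1: Lemma \ref{avg} applies to each $b_k$.}
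For $b_1$ take $\Psi_{ij}=\chi(z)(p_i-p_j)V'(r_{i+1})$. Its $E_{ij}$-average vanishes for $|i-j|\ge2$ by Lemma \ref{coll}.

For the other three, consider, for a function $\phi$ and a number $a$,
\[
\Phi_{ij}=(p_i-p_j)(p_j-a)\phi'(r_i)+\big(V'(r_i)-V'(r_j)\big)\phi(r_i).
\]
For $i\ne j$ we have $\Phi_{ij}=X_{ij}[\phi(r_i)(p_j-a)]$, so $E_{ij}\Phi_{ij}=0$. When $a=\bar p$, summing first over $j$ gives the identity
\begin{equation}\label{key}
\sum_{i,j}\kappa_i\kappa_j\Phi_{ij}
=\sum_i\kappa_i\Big[\big(V'(r_i)-\hat\tau\big)\phi(r_i)-\hat\vartheta\,\phi'(r_i)\Big]
=\sum_i\kappa_i\,(\mathcal T_{\hat\tau,\hat\vartheta}\phi)(r_i).
\end{equation}
We now read $a=\bar p$, $\hat\tau$ and $\hat\vartheta$ as functions of the variable $z$. The choice $\Psi_{ij}=\chi(z)\Phi_{ij}$ with $\phi(r)=r$ represents $b_2$. The choice $\Psi_{ij}=\chi_1(z)\Phi_{ij}$ with $\phi=\phi_G(\cdot\,;\hat\tau,\hat\vartheta)$ represents $b_3$ for $G=r$ and $b_4$ for $G=V$. In all three cases, using Lemma \ref{stein} for the last two,
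\[
|\Psi_{ij}|+|\nabla_z\Psi_{ij}|\lesssim1+|\omega_i|^2+|\omega_j|^2\lesssim W_{ij}.
\]
Together with \eqref{disc} and \eqref{d}, this shows that
\[
g=|\mathcal E|+C\big(d+|b_1|+|b_2|+|b_3|+|b_4|\big)
\]
satisfies the required bound for any fixed $C$.

\emph{Step 2: proof of \eqref{lip}.}
Let $v\in B_{2\varrho}$. We distinguish three cases.

Suppose first that $u^N\notin B_{3\varrho}$ or $d>1$. Then $1\lesssim|u^N-v|+d$, and \eqref{d} gives
\[
|\bar J-f(v)|\lesssim1+|u^N|+d\lesssim|u^N-v|+d .
\]

Suppose next that $u^N\in B_{3\varrho}$, $d\le1$ and $\hat\vartheta\le\vartheta_0$. Convexity of $V$ gives $\bar V-V(\bar r)\le\overline{rV'(r)}-\hat\tau\bar r$. Hence
\[
3\vartheta_0\le\bar e-\tfrac12\bar p^{\,2}-V(\bar r)=\tfrac12\hat\vartheta+\bar V-V(\bar r)\le\tfrac32\hat\vartheta+b_2 .
\]
Thus $b_2\ge\vartheta_0$, and $|\bar J-f(v)|\lesssim1\lesssim b_2$.

In the remaining case $\chi=\chi_1=1$. The Gibbs measure with parameters $(\hat\tau,\bar p,\hat\vartheta)$ has mean
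\[
\hat u=\big(\langle r\rangle_{\hat\tau,\hat\vartheta},\ \bar p,\ \tfrac12\bar p^{\,2}+\tfrac12\hat\vartheta+\langle V\rangle_{\hat\tau,\hat\vartheta}\big).
\]
Therefore $u^N-\hat u=(b_3,0,b_4)$ and $f(\hat u)=-(\bar p,\hat\tau,\bar p\,\hat\tau)$. The points $\hat u$ and $v$ lie in a fixed compact convex subset of $\mathcal U$, on which $f$ is Lipschitz. We conclude that
\[
|\bar J-f(v)|\le|\bar J-f(\hat u)|+|f(\hat u)-f(v)|\lesssim d+|b_1|+|b_3|+|b_4|+|u^N-v| .\qedhere
\]
\end{proof}

\subsubsection{Pathwise estimate for $R$ up to the stopping time $T_N$}\label{local}

The constant $A$ does not depend on $\eta$. We fix $\eta=1/(2C_0A)$ and $c_2=c_1\eta^3/2$, and define
\[
T_N=T\wedge\inf\big\{t>0:\ \|R\|_{L^1(Q_t)}\ge c_2\eps^2\big\}.
\]
Equation \eqref{Y} is \eqref{forced} with $F=\eps\alpha^{-2}\Pi R$. On $Q_{T_N}$ this source satisfies
\begin{equation}\label{F}
[F]\le\frac{1+\eta^{-1}}{\eta^2\eps}\,\|R\|_{L^1(Q_{T_N})}\le c_1\eps .
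\end{equation}
By Proposition \ref{stab}, $Y$ takes values in $B_{2\varrho}$ up to time $T_N$. So $\tilde f(Y)=f(Y)$, and we may use \eqref{lip} with $v=Y(t,x)$. Then \eqref{R}, \eqref{P} and Young's inequality give
\[
\|R\|_{L^1(Q_{T_N})}\le\|Z\|_{L^1(Q_T)}+C_0\eta\Big(A\|R\|_{L^1(Q_{T_N})}+\|g\|_{L^1(Q_T)}\Big).
\]
Since $C_0\eta A=1/2$, we obtain
\begin{equation}\label{Rest}
\|R\|_{L^1(Q_{T_N})}\le2\|Z\|_{L^1(Q_T)}+\|g\|_{L^1(Q_T)} .
\end{equation}

\subsubsection{Final step: $T_N=T$ and passage to the limit}\label{final}

For $\eps\le\lambda\le1$ let
\[
\Omega_\lambda=\big\{2\|Z\|_{L^1(Q_T)}+\|g\|_{L^1(Q_T)}<c_2\lambda\eps^2\big\}.
\]
Lemma \ref{Zest}, Proposition \ref{current} and Markov's inequality give
\begin{equation}\label{prob}
\PP[\Omega_\lambda^c]\lesssim\lambda^{-1}\eps^{-2}(m/\ell)^{1/2}.
\end{equation}
On $\Omega_\lambda$, \eqref{Rest} gives $\|R\|_{L^1(Q_{T_N})}<c_2\lambda\eps^2\le c_2\eps^2$. The function $t\mapsto\|R\|_{L^1(Q_t)}$ is continuous, so $T_N=T$. The first inequality in \eqref{F} now gives $[F]\lesssim\lambda\eps$. By Proposition \ref{stab} and $e^{-1/\eps}\le\eps^2$,
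\[
\|u^N-u^\eps\|_{L^1(Q_T)}\le\|R\|_{L^1(Q_T)}+\|Y-u^\eps\|_{L^1(Q_T)}\lesssim\lambda\eps\qquad\text{on }\Omega_\lambda .
\]
Together with \eqref{prob} and \eqref{size}, this proves \eqref{rate}.

Now let $\eps\to0$ and $\eps^8N\to\infty$. Since $u^\eps\to u$ in $L^1(Q_T)$, taking $\lambda=1$ shows that $u^N\to u$ in $L^1(Q_T)$ in probability. By \eqref{lip} with $v=u(t,x)$, also $\mathcal J\to f(u)$ in the same sense. Testing \eqref{uN} with $\varphi$ gives
\[
\int_\T\varphi\,u^N(t)=\int_\T\varphi\,u^N(0)+\int_{Q_t}\big(\eps\varphi''u^N+\varphi'\mathcal J\big)+\int_\T\varphi\,M(t).
\]
We have $|\int\varphi\,(\kappa_i-\kappa_{i+1})|\le\|\varphi'\|_{L^\infty}N^{-2}$. By Doob's inequality, \eqref{bracket} and Lemma \ref{energy},
\[
\E\sup_{t\le T}\Big|\int_\T\varphi\,M(t)\Big|^2\lesssim\|\varphi'\|^2_{L^\infty}\,\frac{\eps m}{N}\longrightarrow0 .
\]
Comparing with \eqref{weak} and using \eqref{init}, we find that $\int\varphi\,u^N(t)\to\int\varphi\,u(t)$ uniformly in $t\le T$, in probability. Finally,
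\[
\Big|\int_\T\varphi\,u^N(t)-\frac1N\sum_i\varphi\Big(\frac iN\Big)\zeta_i(t)\Big|\lesssim\|\varphi'\|_{L^\infty}\,\frac\ell N\,\ww .
\]
This proves \eqref{hydro} and completes the proof of Theorem \ref{main}.\qed

\section{The hydrodynamic limit for lattice gases}\label{s5}

\subsection{The model and its flux}

In this section $\omega_i\in\{0,1,\dots,n\}$. We put $\zeta_i^a=\mathbf 1_{\{\omega_i=a\}}$ and $\zeta_i=(\zeta_i^1,\dots,\zeta_i^n)$. For arbitrary rates $c(a,b)\ge0$ let
\[
\mathcal A\Phi(\omega)=\sum_ic(\omega_i,\omega_{i+1})\big(\Phi(\omega^{i,i+1})-\Phi(\omega)\big),
\]
where $\omega^{i,j}$ is $\omega$ with the sites $i$ and $j$ exchanged. Conditioning the uniform measure on $\zeta_i+\zeta_j$ gives
\[
E_{ij}\Phi(\omega)=\tfrac12\big(\Phi(\omega)+\Phi(\omega^{i,j})\big).
\]
We again use the generator \eqref{gen}. We assume neither attractiveness nor any knowledge of its invariant measures. Constants may now depend on $n$ and on the rates.

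We have $\mathcal A\zeta_i=J_{i-1}-J_i$, where
\[
J_i^a=\sum_{b=0}^n\big(c(a,b)\,\zeta_i^a\zeta_{i+1}^b-c(b,a)\,\zeta_i^b\zeta_{i+1}^a\big).
\]
For densities $u=(u^1,\dots,u^n)$ in the open simplex, put $u^0=1-\sum_{a\ge1}u^a$ and $\pi_u(\{a\})=u^a$. The mean of $J_i$ under the product measure is the flux
\begin{equation}\label{gasflux}
f^a(u)=u^a\sum_{b=0}^n\big(c(a,b)-c(b,a)\big)u^b,\qquad a=1,\dots,n .
\end{equation}

\subsection{The limit beyond shocks}

We define $u^N=\bar\zeta$ as before, now with block length $\ell=\lceil(\eps N)^{2/3}\rceil$.

\begin{theorem}\label{gas}
Let $u_*$ be a point of the open simplex at which the Jacobian of \eqref{gasflux} has $n$ distinct real eigenvalues. Let $u_0$ satisfy \eqref{small}, and start the lattice gas from $\bigotimes_i\pi_{u_0(i/N)}$. There are $C,\eps_0>0$ such that, for $N^{-1/7}\le\eps\le\eps_0$ and $\eps\le\lambda\le1$,
\[
\PP\Big[\|u^N-u^\eps\|_{L^1(Q_T)}\le C\lambda\eps\Big]\ge1-\frac{C}{\lambda\,(\eps^7N)^{1/3}} .
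\]
If $\eps\to0$ and $\eps^7N\to\infty$, then $u^N$ converges in $L^1(Q_T)$, in probability, to the entropy solution for the flux \eqref{gasflux}, and \eqref{hydro} holds.
\end{theorem}

\begin{proof}
Set $w_i=1$ and $m=1$, and let $\pi$ be the uniform measure. Then \eqref{scales} holds and Lemma \ref{energy} is trivial. The total jump rate across a bond is $O(\eps N^2)$, so \eqref{uN}--\eqref{bracket} and Lemma \ref{Zest} are unchanged. It remains to check \eqref{D} and Proposition \ref{current}.

The operator $\mathcal A$ need not preserve $\pi$. By $\log y\le y-1$, the bond $(i,i+1)$ of $N\mathcal A$ contributes to $\mathcal H'(t)$ at most
\[
2N\int c(\omega_i,\omega_{i+1})\,\psi_t\,(\sigma_i\psi_t-\psi_t)\,d\pi\le CND_{i,i+1}^{1/2}\le4\eps N^2D_{i,i+1}+\frac{C'}{\eps}.
\]
Therefore
\[
\mathcal H'(t)\le-4\eps N^2\sum_iD_{i,i+1}+\frac{C'N}{\eps}.
\]
Since $\mathcal H(0)\lesssim N$, the left side of \eqref{D} is $O((\eps N)^{-2})=O(\ell^{-3})$. The rest of Lemma \ref{entropy}, and Lemma \ref{avg}, hold with the same proofs.

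Let $\theta_i$ consist of all the variables $\zeta_i^a$, $\zeta_{i+1}^b$ and $\zeta_i^a\zeta_{i+1}^b$. For each pair $a,b$, apply Lemma \ref{avg} with $\Psi_{ij}=(\zeta_i^a-\zeta_j^a)\zeta_{i+1}^b$. The corresponding double sum is
\[
G^{ab}=\sum_i\kappa_i\zeta_i^a\zeta_{i+1}^b-\Big(\sum_i\kappa_i\zeta_i^a\Big)\Big(\sum_i\kappa_i\zeta_{i+1}^b\Big).
\]
It is a Lipschitz function of the bounded vector $\Theta$, so $\E\|G^{ab}\|_{L^1(Q_T)}\lesssim\ell^{-1/2}$. Shifting the index in the last factor costs $O(1/\ell)$. Hence
\[
|\bar J-f(u^N)|\lesssim\frac1\ell+\sum_{a,b}|G^{ab}| .
\]
As $f$ is Lipschitz on the closed simplex, this gives Proposition \ref{current}.

The arguments of Sections \ref{local} and \ref{final} now apply. In \eqref{prob} we have $\eps^{-2}(m/\ell)^{1/2}\simeq(\eps^7N)^{-1/3}$, which gives the stated bound.
\end{proof}

\begin{remark}
Corollary \ref{line} also holds for the lattice gas, with the same proof, under the condition $\eps^7N\to\infty$.
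\end{remark}

Finally, take three states, label them $-1,0,1$, and let $c(a,b)=(b-a)_+$. Up to reflection this is the model of Fritz and T\'oth \cite{FT}. Let $\rho$ be the density of zeros and $v$ the mean spin.

\begin{corollary}
Suppose that the initial profile $(\rho_0,v_0)$ satisfies \eqref{small} for a state $u_*$ at which all three species have positive density. If $\eps\to0$ and $\eps^7N\to\infty$, then the empirical profiles of the Fritz--T\'oth model converge in probability, along the whole sequence, to the entropy solution of \eqref{leroux}.
\end{corollary}

\begin{proof}
Here $c(a,b)-c(b,a)=b-a$. By \eqref{gasflux}, the fluxes of $\rho$ and $v$ are $\rho v$ and $\rho+v^2-1$. The characteristic polynomial of the Jacobian has discriminant $v^2+4\rho>0$, so Theorem \ref{gas} applies.
\end{proof}

\begin{thebibliography}{GPV88}

\bibitem[ABC94]{ABC} N.~D. Alikakos, P.~W. Bates and X.~Chen. Convergence of the Cahn--Hilliard equation to the Hele-Shaw model. \emph{Arch. Rational Mech. Anal.} 128 (1994).

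\bibitem[ABK18]{ABK} D.~C. Antonopoulou, D.~Bl\"omker and G.~D. Karali. The sharp interface limit for the stochastic Cahn--Hilliard equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

\bibitem[AOT14]{AOT} A.~Azouani, E.~Olson and E.~S. Titi. Continuous data assimilation using general interpolant observables. \emph{J. Nonlinear Sci.} 24 (2014).

\bibitem[BB05]{BB} S.~Bianchini and A.~Bressan. Vanishing viscosity solutions of nonlinear hyperbolic systems. \emph{Ann. of Math.} 161 (2005), 223--342.

\bibitem[BD23]{BD} A.~Bressan and C.~De Lellis. A remark on the uniqueness of solutions to hyperbolic conservation laws. \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\bibitem[BO14]{BO} N.~Braxmeier-Even and S.~Olla. Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise. \emph{Arch. Ration. Mech. Anal.} 213 (2014).

\bibitem[Bre00]{B} A.~Bressan. \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}. Oxford University Press, 2000.

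\bibitem[BYZ19]{BYZ} \v{L}.~Ba\v nas, H.~Yang and R.~Zhu. Sharp interface limit of stochastic Cahn--Hilliard equation with singular noise. arXiv preprint, May 2019.

\bibitem[DD03]{DD} G.~Da Prato and A.~Debussche. Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31 (2003).

\bibitem[DV00]{DV} L.~Desvillettes and C.~Villani. On the spatially homogeneous Landau equation for hard potentials. Part II: $H$-theorem and applications. \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem[Fri11]{F} J.~Fritz. Microscopic theory of isothermal elastodynamics. \emph{Arch. Ration. Mech. Anal.} 201 (2011).

\bibitem[FT04]{FT} J.~Fritz and B.~T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. \emph{Comm. Math. Phys.} 249 (2004).

\bibitem[GPV88]{GPV} M.~Z. Guo, G.~C. Papanicolaou and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118 (1988).

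\bibitem[KL99]{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem[KMP82]{KMP} C.~Kipnis, C.~Marchioro and E.~Presutti. Heat flow in an exactly solvable model. \emph{J. Stat. Phys.} 27 (1982).

\bibitem[MO18]{MO} S.~Marchesani and S.~Olla. Hydrodynamic limit for an anharmonic chain under boundary tension. \emph{Nonlinearity} 31 (2018).

\bibitem[OVY93]{OVY} S.~Olla, S.~R.~S. Varadhan and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993).

\bibitem[OX20]{OX} S.~Olla and L.~Xu. Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit. \emph{Nonlinearity} 33 (2020).

\bibitem[Rez91]{R} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$. \emph{Comm. Math. Phys.} 140 (1991).

\bibitem[Ste86]{S} C.~Stein. \emph{Approximate Computation of Expectations}. Institute of Mathematical Statistics, 1986.

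\bibitem[TV03]{TV} B.~T\'oth and B.~Valk\'o. Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws. \emph{J. Stat. Phys.} 112 (2003).

\bibitem[Yau91]{Y} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22 (1991).

\end{thebibliography}

\end{document}
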